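\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fq}{\mathfrak q}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}

\title{Integrability of contracted Gaudin models\\ on arbitrary symplectic leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

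\begin{document}
\maketitle

\begin{abstract}
\noindent
The spectral invariants of a Gaudin model remain in involution after an In\"on\"u--Wigner contraction. We study whether there are enough of them, for every simple Lie algebra and every symplectic leaf, in the rational, trigonometric and elliptic cases. The contracted models are always integrable in the noncommutative sense. Assuming a regular external field in the rational case, we express the number of missing Liouville integrals as a sum of local terms. It vanishes on all leaves of the Gaudin models and of the Lagrange chains. It vanishes on all leaves of all contracted rational models exactly for $\mathfrak{sl}(2)$, $\mathfrak{sl}(3)$, $\mathfrak{sl}(4)$, $\mathfrak{so}(5)$, $\mathfrak{so}(7)$, $\mathfrak{so}(8)$ and $G_2$. As by-products we obtain a proof of Elashvili's conjecture without case analysis, and we decide Mathevet's extension of it for every simple Lie algebra.
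\end{abstract}

\noindent Keywords: Gaudin models, algebraic contractions, complete integrability, singular coadjoint orbits, Takiff algebras.

\section{Introduction}

The Gaudin model \cite{Ga} is a chain of spins with long-range interaction, governed by a linear $r$-matrix algebra. Musso, Petrera and Ragnisco \cite[Theorem 3.1]{MPR} proved that this algebra survives when the poles of the Lax matrix collide and the spin algebra contracts to a jet algebra $\g[t]/t^m$. Their theorem covers rational, trigonometric and elliptic $r$-matrices, and it shows that the spectral invariants of the contracted model are in involution.

Liouville integrability also requires the number of independent invariants to be half the dimension of the phase space. The phase space is a coadjoint orbit of the contracted algebra, and on a singular orbit the spectral curve degenerates. In this paper we count the invariants on \emph{every} orbit (Theorem \ref{main}). With a regular external field in the rational case, they always suffice before contraction. After contraction they need not: an $\mathfrak{sl}(5)$ Lagrange top has a leaf of dimension $30$ with at most $14$ of them. Further integrals then appear, and they make the model integrable in the noncommutative sense on every leaf. For the rational models we also find all the simple Lie algebras for which no invariant is ever lost (Theorem \ref{class}).

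Completeness on generic leaves has long been known \cite{AHH,Be,Bt,Mk}; see \cite{Ch,FFT} for models with higher poles. On singular leaves the closest results concern Hitchin systems with simple poles. They cover parahoric structures \cite{BKV}, arbitrary residues for $GL_n$ \cite{LL}, and nilpotent residues for the other classical groups \cite{WWW}. For one simple pole in the rational case the invariants form a Mishchenko--Fomenko algebra. Panyushev and Yakimova \cite{PY} proved it complete on regular and semisimple orbits for every regular shift (see also \cite{CRR}), and on all orbits for a generic shift. The latter result rests on Elashvili's conjecture, whose published proofs use computer calculations for some exceptional orbits \cite{Ya,dG,CM}. We obtain all orbits and all regular shifts, and deduce that conjecture. Mathevet \cite{Ma} conjectured an extension of it to jet algebras and proved this for regular and subregular leading coefficients, hence for $\mathfrak{sl}(2)$ and $\mathfrak{sl}(3)$. We show that it holds for five more simple Lie algebras and fails for all the others.

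Several ideas are borrowed. Proving isotropy by reduction to a Borel subalgebra is the method of Ginzburg \cite{Gi}. Lemma \ref{borel} is a form of the classical isotropy of orbital varieties \cite[\S3.3]{CG}, and Lemma \ref{cont} is close to a property of symplectic resolutions \cite{Ka}. Theorem \ref{crit} is modelled on Bolsinov's criterion \cite{Bo}. To our knowledge Theorems \ref{main}, \ref{crit} and \ref{class} are new.

\section{Belavin--Drinfel'd $r$-matrices and contracted Gaudin models}

Let $\g$ be a complex simple Lie algebra of rank $\ell$, with adjoint group $G$ and Killing form $(\cdot,\cdot)$. An element of $\g$ is \emph{regular} if its centraliser has dimension $\ell$. We use constantly the identity
\[
(L,[X,Y])=(X,[Y,L])=-(Y,[X,L]).
\]
Let a discrete group $\Gamma\subset\C$ act on $\g$ by automorphisms $A_\gamma$ of finite order, with fixed subalgebra $\g^\Gamma$. There are three cases:
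\begin{itemize}
\item rational: $\Gamma=0$;
\item trigonometric: $\Gamma=2\pi{\rm i}\,\mathbb Z$, and $\g^\Gamma$ is abelian;
\item elliptic: $\Gamma$ is a lattice and $\g^\Gamma=0$, which forces $\g$ to be of type $A$.
\end{itemize}
Let $\Sigma$ be the compact curve obtained from $\C/\Gamma$ by adding $\infty$ in the first case and the two ends $\pm\infty$ in the second. Let $\Sigma'$ be its finite cover defined by the kernel of the action.

A rational map $F:\Sigma'\to\g$ is \emph{normalised} if $F(\la+\gamma)=A_\gamma F(\la)$ and the following holds at infinity. In the rational case $F(\infty)=0$. In the trigonometric case the values $F(\pm\infty)$ are finite, hence in $\g^\Gamma$, and have sum zero. We need two elementary facts.
\begin{itemize}
\item[(N1)] Any polar parts at finitely many points of $\C/\Gamma$ belong to exactly one normalised function.
\item[(N2)] If $F_1,F_2$ are normalised, the residues of $(F_1,F_2)\,d\la$ on $\C/\Gamma$ have sum zero.
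\end{itemize}
Uniqueness in (N1) is Liouville's theorem. For existence one uses, on each eigenspace of $\Gamma$, translates and derivatives of $1/\la$, of $\frac12\coth\frac\la2$ or $e^{a\la}/(e^\la-1)$ with $0<a<1$, or of a Kronecker function. Fact (N2) is the residue theorem, since the total residue at infinity is zero.

Let $r(\la)\xi$ be the normalised function whose only polar part is $\xi/\la$. Up to a rescaling of $\la$, the operators $r(\la)\in\operatorname{End}\g\simeq\g\otimes\g$ are the three families of solutions of the classical Yang--Baxter equation \cite{BD} used in \cite{MPR}. Fix an external field $\tau\in\g^\Gamma$, sites $\la_1,\dots,\la_n$ distinct modulo $\Gamma$, and multiplicities $m_i\ge1$. The contracted Lax matrix is
\begin{equation}\label{lax}
L(\la)=\tau+\sum_{i=1}^n\sum_{j=0}^{m_i-1}\frac{(-1)^j}{j!}\,r^{(j)}(\la-\la_i)\,y_{i,j},\qquad y_{i,j}\in\g .
\end{equation}
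The Gaudin model has all $m_i=1$. Theorem 3.1 of \cite{MPR} concerns $n=1$, up to the signs of the variables. The Lagrange chains have $\g=\mathfrak{sl}(2)$ and all $m_i=2$.

At the site $\la_i$ put $t=\la-\la_i$. The residue pairing identifies the polar part $\sum_jy_{i,j}t^{-j-1}$ with an element of $(\g[t]/t^{m_i})^*$. A symplectic leaf is a product $\cO=\cO_1\times\dots\times\cO_n$, where $\cO_i$ is an orbit of $G[[t]]$ acting on polar parts by conjugation. A tangent vector is a normalised function $\delta L$, with poles only at the sites, such that at each site
\begin{equation}\label{tan}
\delta L-[X,L]\in\g[[t]]\quad\text{for some }X\in\g[[t]].
\end{equation}
The symplectic form is $\omega(\delta_1,\delta_2)=\sum_i\Res_{\la_i}(L,[X_1,X_2])$.

The \emph{spectral invariants} are the functions $H=P(L(\mu))$, where $P\in\C[\g]^G$ and $\mu\in\C$ is not a site. The formula
\begin{equation}\label{flow}
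\delta_HL=[M_\mu,L],\qquad M_\mu(\la)=r(\la-\mu)\nabla P(L(\mu)),
\end{equation}
defines a tangent vector, with $X=M_\mu$, because $\nabla P(L(\mu))$ commutes with $L(\mu)$. By (N2),
\[
\omega(\delta_H,\delta)=\sum_i\Res_{\la_i}(M_\mu,\delta L)=-\Res_\mu(M_\mu,\delta L)=-\delta H .
\]
So \eqref{flow} is the Hamiltonian flow of $H$, and we recover the involutivity proved in \cite{MPR}. Let $k(\cO)$ be the number of independent spectral invariants on $\cO$. They are \emph{complete} on $\cO$ if $2k(\cO)=\dim\cO$.

\section{Integrability of the contracted models}

The count will be made of local terms, which we define first. In the definitions and lemmas of this section $\g$ may be reductive, with a nondegenerate invariant form, and the coefficients may lie in any algebraically closed extension of $\C$.

For $L\in\g((t))$, the skew form $(L,[\cdot,\cdot])$ on the free module $\g[[t]]$ has a \emph{normal basis} $\{a_j,b_j,c_p\}$. In this basis the only nonzero pairings are
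\[
(L,[a_j,b_j])=t^{e_j},\qquad e_j\in\mathbb Z .
\]
The $c_p$ span $\ker\ad L$. The $t^{e_j}$, each taken twice, are the nonzero elementary divisors of $\ad L$. We call the $e_j$ the \emph{exponents} of $L$, and define its \emph{defect} by
\[
d(L)=2\sum_j\max(e_j,0).
\]
Consider the space
\[
T(L)=\frac{\{N\in\g((t)):[N,L]\in\g[[t]]\}}{\{N\in\g[[t]]:[N,L]\in\g[[t]]\}+\ker\ad L},\qquad
\sigma(N_1,N_2)=\Res\,(L,[N_1,N_2]).
\]
It has the basis $t^{-s}a_j$, $t^{-s}b_j$ with $1\le s\le e_j$. The form $\sigma$ pairs $t^{-s}a_j$ with $t^{s-e_j-1}b_j$. Hence $(T(L),\sigma)$ is a symplectic space of dimension $d(L)$.

An orbit of polar parts is \emph{unramified} if it contains $h(t)+x/t$, where the coefficients of $h(t)=\sum_{j\ge2}h_jt^{-j}$ lie in a Cartan subalgebra and commute with $x$. The element $x$ is otherwise arbitrary, so every simple pole is unramified. We recall the standard splitting lemma.

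\begin{lemma}\label{split}
Let $L=ht^{-m}+O(t^{1-m})$ with $m\ge1$ and $h$ semisimple. Suppose the polar part of $L$ lies in the centraliser $\fl$ of $h$. Then $L$ is $G[[t]]$-conjugate to some $L'\in\fl((t))$ with the same polar part. The exponents of $L$ are those of $L'-ht^{-m}$ in $\fl$, together with copies of $-m$.
\end{lemma}

\begin{proof}
Suppose the $\fl^\perp$-component of $L$ begins with $Ct^s$, $s\ge0$. Choose $Y\in\fl^\perp$ with $[Y,h]=-C$. Conjugation by $\exp(t^{s+m}Y)$ changes $L$ by $-Ct^s+O(t^{s+1})$. Iterating gives $L'$. On $\fl^\perp[[t]]$ the operator $t^m\ad L'$ is invertible, and $h$ is central in $\fl$.
\end{proof}

Now let $K\supset\C$ be a field with two $\C$-linear derivations $\p_1,\p_2$. Call $L\in\g(K)$ \emph{isospectral} if $\p_aP(L)=0$ for $a=1,2$ and all $P\in\C[\g]^G$. Fix a Borel subgroup $B$, with Lie algebra $\fb$ and nilradical $\fn$.

\begin{lemma}\label{borel}
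If $L$ is isospectral, then $\p_aL=[M_a,L]$ for some $M_a\in\g(K)$, and
\[
\Phi(L)=(L,[M_1,M_2])
\]
does not depend on the choice of the $M_a$. If $L=\Ad_gL'$ with $g\in G(K)$ and $L'\in\fb(K)$, then
\begin{equation}\label{phi}
\Phi(L)=(L',[X_1,X_2])+(X_1,\p_2L')-(X_2,\p_1L'),\qquad X_a=g^{-1}\p_ag .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $K$ algebraically closed. An element algebraic over the constants of $\p_1,\p_2$ is constant. So the semisimple part of $L$ is conjugate to a constant element of the Cartan subalgebra. The nilpotent part is then conjugate, within the centraliser of that element, to an element of $\fn(\C)$. Thus $L=\Ad_{g_0}\gamma$ with $\gamma\in\fb(K)$ constant, and we can take $M_a=(\p_ag_0)g_0^{-1}$. Independence of the choice follows from $\Phi(L)=(M_1,\p_2L)=-(M_2,\p_1L)$.

For any decomposition $L=\Ad_gL'$ we can take $M_a=\Ad_g(M_a'+X_a)$, where $\p_aL'=[M'_a,L']$. Therefore
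\begin{equation}\label{gauge}
\Phi(L)=\Phi(L')+(L',[X_1,X_2])+(X_1,\p_2L')-(X_2,\p_1L').
\end{equation}
It remains to show that $\Phi$ vanishes on isospectral elements of $\fb(K)$. Such an element $L'$ has constant Cartan component, so $\p_aL'\in\fn(K)$. Since $(\fb,\fn)=0$, formula \eqref{gauge} shows that conjugating it by $B(K)$ does not change $\Phi$. Conjugation by $G(\C)$ never changes $\Phi$.

Let $L\in\fb(K)$, and write $g_0=b_1wb_2$ in the Bruhat decomposition, with $w\in G(\C)$. Both $\gamma$ and $\Ad_{wb_2}\gamma=\Ad_{b_1}^{-1}L$ lie in $\fb(K)$. Hence
\[
\Phi(L)=\Phi(\Ad_{wb_2}\gamma)=\Phi(\Ad_{b_2}\gamma)=\Phi(\gamma)=0 .\qedhere
\]
\end{proof}

The next lemma is the key point: $\Phi$ acquires no pole where the adjoint orbit of $L$ degenerates.

\begin{lemma}\label{cont}
Let $\E\supset\C$ be algebraically closed. Let $\p_a=\p_a^0+f_a\,d/dt$, where $\p_a^0$ is a derivation of $\E$ acting on coefficients and $f_a\in\E[[t]]$. If $L\in\g(\E[[t]])$ is isospectral, then $\Phi(L)\in\E[[t]]$. If moreover $f_1=f_2=0$, then
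\[
\Phi(L)|_{t=0}=\Phi(L(0)).
\]
\end{lemma}

\begin{proof}
By Puiseux's theorem, $L$ lies in a Borel subalgebra defined over $\E((v))$, where $v^q=t$ for some $q$. The variety $G/B$ is projective and $G\to G/B$ is locally trivial. Hence $L=\Ad_gL'$ with $g\in G(\E[[v]])$ and $L'\in\fb(\E[[v]])$.

The right-hand side of \eqref{phi} is bilinear and alternating in $(\p_1,\p_2)$. After expansion, each term therefore contains $d/dt=q^{-1}v^{1-q}d/dv$ at most once. So $\Phi(L)$ lies in $v^{1-q}\E[[v]]\cap\E((t))=\E[[t]]$. If $f_1=f_2=0$, set $v=0$ in \eqref{phi}. The result is the same formula for $L(0)=\Ad_{g(0)}L'(0)$.
\end{proof}

We return to the Lax matrix \eqref{lax}. Its exponents at $\la_i$ are determined by the orders of the minors of $\ad L$, so they are constant on a dense open subset of a leaf. Let $d_i$ be the corresponding value of the defect.

\begin{theorem}\label{main}
Let $\cO$ be any symplectic leaf of the rational, trigonometric or elliptic model \eqref{lax}, for any simple $\g$.
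\begin{itemize}
\item[(i)] The rational functions on $\cO$ that Poisson commute with all spectral invariants form a field of transcendence degree $\dim\cO-k(\cO)$. That is, the model is integrable in the noncommutative sense of \cite{Ne}.
\item[(ii)] Assume, in the rational case only, that $\tau$ is regular. Then
\[
\dim\cO-2k(\cO)=d_1+\dots+d_n .
\]
\item[(iii)] If $\cO_i$ is unramified, or if its leading coefficient is regular, then $d_i=0$.
\end{itemize}
\end{theorem}

\begin{proof}
We work at the generic point of the leaf. Let $\E$ be an algebraic closure of $\C(\cO)$, and regard $L$ as a Lax matrix with coefficients in $\E$. Its defect at $\la_i$ is $d_i$. Tangent vectors are the $\C$-linear derivations $\p$ of $\E$, acting on the coefficients of $L$.

Let $\cH$ be the span of the flows \eqref{flow}; it has dimension $k(\cO)$. Its $\omega$-orthogonal $\cV$ consists of the $\p$ with $\p P(L(\la))\equiv0$ for all $P$. Since $\cH\subset\cV$, the form $\omega$ has rank $\dim\cO-2k(\cO)$ on $\cV$.

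\medskip\noindent\emph{A residue formula.} Let $\p_1,\p_2\in\cV$. Lemma \ref{borel}, applied in the function field $\E(\Sigma')$, gives $M_1$, $M_2$ and $\Phi(L)$. The function $\Phi(L)$ is $\Gamma$-periodic. Take any $\E$-point of $\Sigma'$ at which $L$ has no pole. The $\p_a$ preserve its local ring, and on the completion they have the form required in Lemma \ref{cont}, with $f_a=\p_at$. So $\Phi(L)$ has poles only at the sites.

At $\la_i$ choose $X_a$ as in \eqref{tan} and put $N_a=M_a-X_a$. Then $[N_a,L]$ is holomorphic, so $N_a$ defines a class in the space $T_i=T(L)$ of that site. The class is independent of the choices. The cross terms $(X_1,[N_2,L])$ and $(X_2,[N_1,L])$ are holomorphic, hence
\[
\Res_{\la_i}\Phi(L)=\Res_{\la_i}(L,[X_1,X_2])+\sigma_i(N_1,N_2).
\]
In the trigonometric case Lemma \ref{cont} gives $\Phi(L)(\pm\infty)=\Phi(L(\pm\infty))$. This is zero by \eqref{phi}, because the abelian algebra $\g^\Gamma$ lies in a fixed Borel subalgebra. The residue theorem on $\Sigma$ now gives
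\begin{equation}\label{res}
\omega(\p_1,\p_2)=-\sum_{i=1}^n\sigma_i(N_1,N_2)-\Res_\infty\Phi(L)\,d\la ,
\end{equation}
where the last term occurs only in the rational case.

The linear map $\cV\to T_1\oplus\dots\oplus T_n$ just defined is surjective. Indeed, let $N$ represent a class in $T_i$. By (N1) there is a normalised $M$ with the polar part of $N$ at $\la_i$ and no other pole. Then $[M,L]$ vanishes at infinity. It satisfies \eqref{tan} with $X=M-N$ at $\la_i$, and with $X=M$ at the other sites. So it belongs to $\cV$, and its image is $N$ in $T_i$ and zero in the other summands.

\medskip\noindent\emph{Proof of (ii).} In the rational case with $\tau$ regular, $\ad L$ has constant rank near $\infty$. As $\p_aL=O(\la^{-1})$, we can choose $M_a=O(\la^{-1})$ there. Then $\Phi(L)=O(\la^{-2})$ and the last term of \eqref{res} vanishes. In all three cases $\omega|_\cV$ is thus the pull-back of a symplectic form under a surjection onto $\bigoplus T_i$. Its rank is $\sum d_i$.

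\medskip\noindent\emph{Proof of (iii).} If the leading term is $xt^{-m}$ with $x$ regular, then $\ad(t^mL)$ has constant rank. All exponents equal $-m$, so $d_i=0$.

Let $\cO_i$ be unramified, with representative $h(t)+x/t$ defined over $\C$. Let $\fl$ be the common centraliser of the $h_j$. Repeated use of Lemma \ref{split} gives
\[
L=\Ad_g\big(h(t)+L'\big),\qquad g\in G(\E[[t]]),\quad L'\in x/t+\fl(\E[[t]]).
\]
Let $\p_1,\p_2\in\cV$. The invariants of $\fl$ are integral over the restricted invariants of $\g$, and $h(t)$ is constant and central in $\fl$. So $L'$ is isospectral in $\fl$, and $\p_aL'=[M_a',L']$ with $M'_a\in\fl(\E((t)))$. Since $\p_aL'$ is holomorphic, we may take $X_a=(\p_ag)g^{-1}$ and $N_a=\Ad_gM'_a$. By Lemma \ref{cont},
\[
\sigma_i(N_1,N_2)=\Res\Phi(L')=\Phi(tL')|_{t=0}=\Phi(x)=0,
\]
because $x$ is constant. But $\cV\to T_i$ is surjective and $\sigma_i$ is nondegenerate. Hence $T_i=0$.

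\medskip\noindent\emph{Proof of (i).} Let $\cG$ be the product of one copy of $G[[t]]$ for each site. In the rational case include the further factor $\{g\in G[[t]]:g(0)=1\}$ at infinity, where $t=1/\la$. Let $j_p(L)$ be the collection of the expansions of $L$ modulo $t^p$ at these points. The group $\cG$ acts on such collections through a connected algebraic quotient.

The rational $\cG$-invariants on the closure of $\cG\cdot j_p(\cO)$ pull back to $\cO$, since their domains of definition are $\cG$-stable. They commute with the spectral invariants, because the expansions of $M_\mu$ in \eqref{flow} lie in the Lie algebra of $\cG$. By Rosenlicht's theorem \cite[\S2.3]{PV}, their differentials cut out the tangent spaces to the orbits on a dense $\cG$-stable open set.

Suppose $\p_1$ annihilates the field described in (i). Then $\p_1\in\cV$. Moreover, for every $p$ there is $X_1$ in the Lie algebra of $\cG$, over $\E$, with $\p_1L-[X_1,L]=O(t^p)$ at all these points. Take any $\p_2\in\cV$, and let $p$ be large compared with the pole orders of $M_2$. At a site,
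\[
\sigma_i(N_1,N_2)=-\Res\,(N_2,\p_1L-[X_1,L])=0 .
\]
At infinity, in the rational case,
\[
\Phi(L)=-(M_2,\p_1L)=(X_1,\p_2L)+O(\la^{-2})=O(\la^{-2}).
\]
By \eqref{res}, $\p_1\in\cV^\perp=\cH$. Conversely, $\cH$ annihilates the field by definition. Its transcendence degree is therefore $\dim\cO-\dim\cH$.
\end{proof}

\section{Singular leaves of chains and tops}

Throughout this section $\tau$ is regular in the rational case.

\begin{corollary}\label{cor}
The spectral invariants are complete on every symplectic leaf of the following models:
\begin{itemize}
\item the rational, trigonometric and elliptic Gaudin models, for every simple $\g$;
\item all contracted $\mathfrak{sl}(2)$ models, in particular the Lagrange chains.
\end{itemize}
The Mishchenko--Fomenko algebra of any regular $\tau\in\g$ is complete on every adjoint orbit.
\end{corollary}

\begin{proof}
Simple poles are unramified, and nonzero elements of $\mathfrak{sl}(2)$ are regular. So Theorem \ref{main} applies. The Mishchenko--Fomenko algebra is generated by the spectral invariants of $\tau+x/\la$.
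\end{proof}

\subsection{The rational models}

The defect $d_i$ is defined through the whole Lax matrix. In the rational case its vanishing turns out to depend on $\cO_i$ alone. For $L\in\g((t))$ put
\[
\fu(L)=\{X(0):X\in\g[[t]],\ [X,L]\in t\g[[t]]\}.
\]
This space is spanned by the values at $t=0$ of the $c_p$ and of those $a_j,b_j$ with $e_j>0$. Hence
\begin{equation}\label{dimu}
\dim\fu(L)=\dim\ker\ad L+2\,\#\{j:e_j>0\}\in\ell+2\,\mathbb Z_{\ge0}.
\end{equation}
The \emph{local index} $\iota(\cO_i)$ is the minimum of $\dim\fu(L)$ over all $L\in\g((t))$ whose polar part lies in $\cO_i$.

Write $L=L_-+L_0+O(t)$, where $L_-$ is the polar part. The space
\[
\mathfrak s=\{X(0):X\in\g[[t]],\ [X,L_-]\in\g[[t]]\}
\]
carries the skew form $\beta_{L_0}(X(0),Y(0))=(L,[X,Y])|_{t=0}$. A normal basis shows that this form is well defined and has kernel $\fu(L)$. Moreover
\begin{equation}\label{beta}
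\beta_{L_0+C}=\beta_{L_0}+(C,[\cdot,\cdot]),\qquad C\in\g .
\end{equation}
So for fixed $L_-\in\cO_i$ we have $\dim\fu(L)=\iota(\cO_i)$ for $L_0$ in a dense open subset of $\g$.

\begin{theorem}\label{crit}
The spectral invariants of the rational model are complete on $\cO$ if and only if $\iota(\cO_i)=\ell$ for every $i$.
\end{theorem}

\begin{proof}
Since $\tau$ is regular, $\dim\ker\ad L=\ell$. By \eqref{dimu}, $d_i=0$ if and only if $\dim\fu(L)=\ell$ at $\la_i$ for general $L\in\cO$. Theorem \ref{main}(ii) now gives necessity. For sufficiency we fix $i$ with $\cO_i\ne\{0\}$ and show that the constant term of $L$ at $\la_i$ can be moved freely.

First we claim that, for general $x$ in a nonzero adjoint orbit, no nonzero element commutes with both $\tau$ and $x$. This condition on $x$ is open and conical. The closure of the cone over the orbit contains a highest root vector $e_\theta$, so it suffices to test $x=e_\theta$. By Kostant's results \cite{Ko} we may assume $\tau\in f+\fb$, where $f$ is the sum of the negative simple root vectors. If $\xi$ commutes with $\tau$ and $e_\theta$, its component of lowest height commutes with $f$ and $e_\theta$. The centraliser of $f$ consists of nilpotent elements, and that of $f+e_\theta$ is a Cartan subalgebra \cite{Ko}. So $\xi=0$.

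Choose $L\in\cO$ whose leading coefficient $x$ at $\la_i$ has this property, and let $L_-$ be its polar part there. Consider the smooth variety of pairs $(\tilde L,g)\in\cO\times G(\C[t]/t^{m_i+1})$ such that $\Ad_g^{-1}\tilde L$ has polar part $L_-$. It is a principal bundle over $\cO$. Send a pair to the constant term of $\Ad_g^{-1}\tilde L$. The differential of this map at $(L,1)$ is
\[
(\delta L,X)\longmapsto(\delta L-[X,L])(0),\qquad\text{$X$ as in \eqref{tan}.}
\]
Let $\xi\in\g$ be orthogonal to its image.

Taking $\delta L=0$, we see that the functional $X\mapsto\Res\,(\xi/t,[X,L])$ on $\g[[t]]$ depends only on the polar part of $[X,L]$. So it equals $-\Res\,(Y,[X,L])$ for some $Y\in\g[[t]]$. Then $N=\xi/t+Y$ satisfies $[N,L]\in\g[[t]]$. Put $M=\xi/(\la-\la_i)$. The function $\delta_1L=[M,L]$ is a tangent vector, with $X_1=M-N$ at $\la_i$ and $X_1=M$ elsewhere. For any tangent vector $\delta$, (N2) gives
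\[
\omega(\delta_1,\delta)=\sum_j\Res_{\la_j}(X_1,\delta L)=-\Res_{\la_i}(N,\delta L)=-\big(\xi,(\delta L-[X,L])(0)\big)=0 .
\]
Hence $[\xi,L(\la)]\equiv0$. So $\xi$ commutes with $\tau$ and $x$, and $\xi=0$.

The map is therefore a submersion at $(L,1)$. It follows that $\dim\fu(\tilde L)=\iota(\cO_i)$ on a nonempty open subset of $\cO$. If $\iota(\cO_i)=\ell$, then $d_i=0$.
\end{proof}

Recall that the index $\ind\fq$ of a Lie algebra $\fq$ is the least dimension of a coadjoint stabiliser. For $L_-=x/t$, the space $\mathfrak s$ is the centraliser $\g_x$, and $\beta_{L_0}=(L_0,[\cdot,\cdot])$. So the local index is $\ind\g_x$. Corollary \ref{cor} and Theorem \ref{crit} give
\[
\ind\g_x=\ell\qquad\text{for every }x\in\g .
\]
This is Elashvili's conjecture. No classification has been used so far.

For a pole of order $m$, consider the centraliser of $t^mL$ in $\g[t]/t^{m+1}$. Evaluation at $t=0$ maps it onto $\fu(L)$, and the kernel is isomorphic to the centraliser of $t^mL_-$ in $\g[t]/t^m$. Thus $\iota$ is the $(m-1,m)$-modality of \cite{Ma}. Conjecture 1.11 of \cite{Ma} is shown there to be equivalent to the statement that this number always equals $\ell$.

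\begin{theorem}\label{class}
For a simple Lie algebra $\g$ the following are equivalent:
\begin{itemize}
\item[(a)] the spectral invariants are complete on every leaf of every rational model \eqref{lax} with regular $\tau$;
\item[(b)] every orbit of polar parts has local index $\ell$, that is, Mathevet's conjecture holds for $\g$;
\item[(c)] $\g$ is of type $A_1$, $A_2$, $A_3$, $B_2$, $B_3$, $D_4$ or $G_2$.
\end{itemize}
\end{theorem}

\begin{proof}
Theorem \ref{crit} shows that (a) and (b) are equivalent.

Assume (c), and suppose some orbit has local index $\iota>\ell$. Choose $L$ with polar part in it and $\dim\fu(L)=\iota$, and write $\fu=\fu(L)$. By \eqref{dimu}, $\dim\fu\ge\ell+2$. We use the argument of Duflo and Vergne \cite{DV}. The form $\beta_{L_0}$ has maximal rank in the family \eqref{beta}, so every form $(C,[\cdot,\cdot])$ vanishes on its kernel. Hence $\fu$ is abelian.

By Borel's fixed point theorem, the closure of $G\cdot\fu$ in the Grassmannian contains a $B$-stable abelian subalgebra $\mathfrak a$. Such a subalgebra is an abelian ideal of $\fb$ spanned by root vectors. The largest dimensions of these ideals are as follows \cite{Ml,Su}:
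\[
\begin{array}{c|ccccccc}
&A_1&A_2&A_3&B_2&G_2&B_3&D_4\\\hline
\max\dim\mathfrak a&1&2&4&3&3&5&6\\
\ell+2&3&4&5&4&4&5&6
\end{array}
\]
Only $\g=\mathfrak{so}(p+2)$ with $p=5,6$ remains. Here the ideal of dimension $p$ is, up to triality, the nilradical of the stabiliser of an isotropic line \cite{Ml,Su}. The opposite parabolic subalgebra is complementary to $\mathfrak a$. Transversality is an open condition, so some conjugate $\fq$ of it is complementary to $\fu$.

Split a normal basis as $\g[[t]]=U'\oplus U$, where $U'$ is spanned by the $a_j,b_j$ with $e_j\le0$. Then $U$ reduces to $\fu$ modulo $t$, so $\fq[[t]]$ is the graph of a linear map $\varphi:U'\to U$. Let $J'$ and $J$ be the Gram matrices of $(L,[\cdot,\cdot])$ on $U'$ and $U$. The matrix $J'^{-1}$ is holomorphic and $J=O(t)$. So the Gram matrix on $\fq[[t]]$,
\[
J'+\varphi^{T}J\varphi=J'\,(1+O(t)),
\]
is invertible over $\C((t))$. This forces $\ind\fq=0$. However, $\fq=(\C\oplus\mathfrak{so}(p))\ltimes\C^p$, and its Levi factor has an open orbit on $(\C^p)^*$ with stabiliser $\mathfrak{so}(p-1)$. In this situation Ra\"is' formula \cite{Ra} gives $\ind\fq=\ind\mathfrak{so}(p-1)=2$. This contradiction proves (b).

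Now assume that (c) fails. Then $\g$ has a Levi subalgebra $\fl$ whose derived algebra $\fl'$ is of type $A_4$, $C_3$ or $B_4$. The Appendix constructs a polar part $L'_-$ in $\fl'$ whose local index exceeds the rank of $\fl'$. Let $h$ be a central element of $\fl$ with centraliser $\fl$, and let $m$ exceed the order of $L'_-$. By Lemma \ref{split} and \eqref{dimu}, every $L$ with polar part $ht^{-m}+L'_-$ satisfies
\[
\dim\fu(L)>\dim(\fl/\fl')+\operatorname{rank}\fl'=\ell .
\]
So (b) fails.
\end{proof}

The failure persists in the trigonometric and elliptic cases. Take one site with local index greater than $\ell$, and a second site with regular leading coefficient. Then $\dim\ker\ad L=\ell$, so the first site has positive defect by \eqref{dimu}.

\subsection{The $\mathfrak{sl}(5)$ Lagrange top}

The loss of an integral can be seen directly in the contraction of two sites. Let $\g=\mathfrak{sl}(5)$ and
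\[
L(\la)=\tau+\frac{y}{\la}+\frac{z}{\la^2}.
\]
Let $\cO$ be the leaf through $z=E_{14}+E_{25}$, $y=E_{43}+E_{54}$. Grade $\g$ by the blocks of sizes $2$ and $3$, so that $z\in\g_1$, $y\in\g_0$ and $\dim\g_1=6$.

The stabiliser of this point consists of the $X_0+tX_1$ with $[X_0,z]=0$ and $[X_0,y]+[X_1,z]=0$. The centraliser of $z$ has dimension $12$ and equals $\g_1\oplus(\g_0)_z$. Every $X_0\in\g_1$ occurs, because $[\g_0,z]=\g_1$. No nonzero $X_0\in(\g_0)_z$ occurs, by the first computation in the Appendix. So the stabiliser has dimension $6+12$, and $\dim\cO=48-18=30$.

Near $\la=0$, any $L\in\cO$ is conjugate to $z/\la^2+y/\la+O(1)$. A further conjugation by $\operatorname{diag}(\la,\la,1,1,1)$ leaves only a simple pole. Therefore
\[
\tr L(\la)^j=\tr\tau^j+\sum_{p=1}^jH_{j,p}\,\la^{-p},\qquad j=2,3,4,5 .
\]
There are at most $14$ independent spectral invariants, whereas $15$ are needed.

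This leaf is a contraction of Gaudin leaves of the same dimension. Indeed, our point is the limit as $\epsilon\to0$ of
\[
\tau+\frac{z+\la y}{\la(\la-\epsilon)}=\tau-\frac{z}{\epsilon\la}+\frac{z+\epsilon y}{\epsilon(\la-\epsilon)} .
\]
The two residues are nilpotent, of Jordan types $(2,2,1)$ and $(4,1)$. Their orbits have dimensions $12$ and $18$. By Corollary \ref{cor}, there are $15$ independent spectral invariants for every $\epsilon\ne0$.

\section{Concluding remarks}

A contraction of a Gaudin model always preserves involutivity and noncommutative integrability. It can destroy the completeness of the spectral invariants, and the loss is measured by the elementary divisors of $\ad L$ at the merged poles.

Some questions are left open. In the trigonometric and elliptic cases Theorem \ref{main} holds for all leaves, but we have not proved that $\iota(\cO_i)=\ell$ implies $d_i=0$. The positive half of Theorem \ref{class} is therefore established only for the rational models. We have not treated solutions of the Yang--Baxter equation outside the three families of \cite{MPR}, nor the quantum models. Finally, it would be interesting to complete the spectral invariants on a defective leaf by polynomial integrals in involution.

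\section*{Appendix: Orbits with large local index}

Let $\g=\bigoplus_{|j|\le s}\g_j$ be a grading with $s\ge1$. For $x\in\g$ put
\[
\nu(x)=\dim\{Z\in\g_{\le0}:[Z,x]\in\g_{-s}\},
\]
and let $\nu$ be the minimum of $\nu(x)$. Choose $x=\sum x_j$ attaining it. We claim that the polar part $L_-=\sum_{j>-s}x_jt^{-s-j}$ has local index
\[
\iota\ge\dim\g_s-\nu .
\]

Let $D$ be the automorphism of $\g((t))$ that multiplies $\g_j$ by $t^{-j}$. Every $L$ with polar part $L_-$ can be written as $t^{-s}Dx(t)$, with $x(t)\in\g[[t]]$ and $x(0)\equiv x$ modulo $\g_{-s}$. Suppose $Y\in\g[[t]]$ satisfies $[Y,x(t)]\in\g_{<0}[[t]]$. Then $X=t^sDY$ lies in $\g[[t]]$, and $[X,L]=D[Y,x(t)]\in t\g[[t]]$. So the component $Y_s(0)=X(0)$ belongs to $\fu(L)$.

The map $\g_{<s}\to\g/\g_{<0}$, $Y\mapsto[Y,x]$, depends only on $x$ modulo $\g_{-s}$. By duality its corank is $\nu(x)$. Since this corank is minimal, the corresponding map for $x(t)$ has a free cokernel of rank $\nu$ over $\C[[t]]$. An element $Y_s\in\g_s[[t]]$ extends to a suitable $Y$ exactly when $[Y_s,x(t)]$ vanishes in this cokernel. Such $Y_s$ form a direct summand of rank at least $\dim\g_s-\nu$. This proves the claim.

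In each of the following three gradings $\dim\g_s=6$.

\medskip\noindent\emph{Type $A_4$.} Use the blocks of sizes $2$ and $3$, so $s=1$. Take $x_1=E_{14}+E_{25}$ and $x_0=E_{43}+E_{54}$. As blocks, $x_1=(0\,|\,I_2)$ and $x_0$ is the $3\times3$ lower shift $S$. For $Z=\left(\begin{smallmatrix}A&0\\C&F\end{smallmatrix}\right)$, the condition $[Z,x]\in\g_{-1}$ reads
\[
Ax_1=x_1F,\qquad x_1C=0,\qquad [F,S]+Cx_1=0 .
\]
The first equation says that $F$ has first column $(f,0,0)^T$ and lower right block $A$. The second says that only the first row of $C$ can be nonzero. Writing $(f,v_1,v_2)$ for the first row of $F$, we find
\[
[F,S]=\begin{pmatrix}v_1&v_2&0\\A_{11}-f&A_{12}-v_1&-v_2\\A_{21}&A_{22}-A_{11}&-A_{12}\end{pmatrix}.
\]
The matrix $Cx_1$ has entries only in positions $(1,2)$ and $(1,3)$. So $v_1=v_2=0$, $A=fI_2$ and $C=0$. Since $Z$ is traceless, $Z=0$. Thus $\nu=0$ and $\iota\ge6>4$.

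\medskip\noindent\emph{Type $C_3$.} Take $s=1$, $\g_0=\mathfrak{gl}(3)$ and $\g_1=S^2\C^3$. Let $x_1$ be nondegenerate, and let $x_0$ be a nonzero element of its stabiliser $\mathfrak{so}(3)$. In degree $1$ the condition on $Z$ gives $Z_0\in\mathfrak{so}(3)$. In degree $0$ it gives $[Z_0,x_0]+[Z_{-1},x_1]=0$. The map $\ad x_1$ sends $\g_{-1}$ isomorphically onto a complement of $\mathfrak{so}(3)$. So $Z_{-1}=0$ and $Z_0\in\C x_0$. Thus $\nu\le1$ and $\iota\ge5>3$.

\medskip\noindent\emph{Type $B_4$.} Take $s=2$, $\g_0=\mathfrak{gl}(4)$, $\g_1=\C^4$ and $\g_2=\Lambda^2\C^4$. Let $x=x_2+x_0+x_{-1}$, where $x_2$ is nondegenerate and $x_0$ is regular semisimple in its stabiliser $\mathfrak{sp}(4)$. Choose $x_{-1}$ with nonzero components along all four eigenvectors of $x_0$. Degree $2$ gives $Z_0\in\mathfrak{sp}(4)$, and degree $1$ gives $Z_{-1}=0$. As in the previous case, degree $0$ gives $Z_{-2}=0$ and $[Z_0,x_0]=0$. Finally, degree $-1$ gives $[Z_0,x_{-1}]=0$, so $Z_0=0$. Thus $\nu=0$ and $\iota\ge6>4$.

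\end{document}
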